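\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\newcommand{\bz}{\mathbf z}
\newcommand{\bw}{\mathbf w}
\newcommand{\one}{\mathbf 1}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\ul}{\underline}
\newcommand{\e}{\varepsilon}

\begin{document}
\title[Multi-solitons in all dimensions]{Existence and classification of multi-solitons for the energy-critical wave equation in all dimensions}
\author{Claude}
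\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $N\geq3$, we determine the parameters for which the focusing energy-critical wave equation has a solution converging in the energy space, as $t\to+\infty$, to a prescribed sum of $K$ traveling ground states with distinct speeds.

For $N\geq 5$ there is no restriction on the parameters, and the set of all such solutions is parametrized by $\R^K$. No rate of convergence is assumed. For $N=3,4$, such a solution exists if and only if an explicit algebraic condition holds. In particular, $2$-solitons and $3$-solitons do not exist in these two dimensions, whereas $4$-solitons exist in dimension $4$.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Statement of the main results}
Let $N\geq3$. We study the equation
\begin{equation}\label{wave}
\Box u:=\partial_t^2u-\Delta u=f(u),\qquad f(u)=|u|^{p-1}u,\qquad p=\tfrac{N+2}{N-2},\qquad x\in\R^N.
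\end{equation}
Solutions are those of the usual Cauchy theory \cite{KM,BCLPZ}: $(u,\partial_tu)$ is continuous in $\dot H^1\times L^2$, and the Strichartz norm $S$ of \eqref{norms} is finite on compact time intervals. The ground state
\[
W(x)=\Big(1+\frac{|x|^2}{N(N-2)}\Big)^{-\frac{N-2}2}
\]
is a stationary solution.

Fix $K\geq2$ and, for $1\le k\le K$, a sign $\iota_k$, a scale $\lambda_k>0$, a position $x_k\in\R^N$ and a speed $\ell_k\in\R^N$. We assume that $|\ell_k|<1$ and that the speeds are distinct. Let $(s_k,y_k)$ be the image of $(t,x-x_k)$ under the Lorentz boost which brings the speed $\ell_k$ to rest, and set
\[
Q_k(y)=\iota_k\lambda_k^{-\frac{N-2}2}W(y/\lambda_k),\qquad W_k(t,x)=Q_k(y_k),\qquad \cW=\sum_kW_k.
\]
A \emph{multi-soliton} with these parameters is a solution $u$ of \eqref{wave}, defined for large $t$, such that
\begin{equation}\label{ms}
\lim_{t\to+\infty}\|\nabla_{t,x}(u-\cW)(t)\|_{L^2}=0.
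\end{equation}
At infinity, $Q_k\sim c_k|y|^{2-N}$ with $c_k=\iota_k(N(N-2)\lambda_k)^{\frac{N-2}2}$. The leading part of the field that the other solitons create near $W_k$ is therefore
\[
\Theta_k(t,x)=\sum_{j\neq k}c_j\Big(|x|^2-t^2+\frac{(t-\ell_j\cdot x)^2}{1-|\ell_j|^2}\Big)^{-\frac{N-2}2}.
\]

\begin{theorem}[Existence of multi-solitons]\label{th:1}
Let $N\geq3$. A multi-soliton with the given parameters exists if and only if
\begin{equation}\label{bal}
\partial_{t,x}^\alpha\Theta_k(1,\ell_k)=0\quad\text{for all $k$ and all $|\alpha|\leq4-N$.}
\end{equation}
In particular, multi-solitons with any parameters exist in every dimension $N\geq5$.
\end{theorem}

\begin{theorem}[Classification of multi-solitons]\label{th:2}
Let $N\geq5$. Let $\mathcal M$ be the set of multi-solitons with the given parameters, two of them being identified if they agree for large $t$.
\begin{itemize}
\item[(i)] Every $u\in\mathcal M$ satisfies $\|\nabla_{t,x}(u-\cW)(t)\|_{L^2}\lesssim t^{-\min(N-4,\frac{N-2}2)}$ for large $t$.
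\item[(ii)] There is $\nu>0$ such that any $u,\tilde u\in\mathcal M$ satisfy $\|\nabla_{t,x}(\tilde u-u)(t)\|_{\dot H^{-1/2}}\lesssim e^{-\nu t}$ for large $t$.
\item[(iii)] There is a bijection $\mathbf A\mapsto u_{\mathbf A}$ from $\R^K$ onto $\mathcal M$ which is continuous in the following sense. For $\mathbf A$ in a compact set, the $u_{\mathbf A}$ are defined on a common interval $[T,\infty)$, and $\nabla_{t,x}(u_{\mathbf A}-u_{\mathbf 0})$ depends continuously on $\mathbf A$ in $L^\infty([T,\infty),\dot H^{-1/2})$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor}
For $N=3,4$, there is no multi-soliton with $K\in\{2,3\}$, and none whose signs are all equal. For $N=3$, there is no multi-soliton with collinear speeds. For $N=4$, there are multi-solitons with $K=4$.
\end{corollary}

The first multi-solitons of \eqref{wave} were built by Martel and Merle \cite{MM1} for $N=5$, with either $K=2$ or collinear speeds. They extended to algebraically decaying solitons the energy and compactness method of \cite{Ma,CMM}. Still for $N=5$, Yuan \cite{Y1} treated non-collinear speeds under a smallness condition, using the refined ansatz of \cite{MM2}, and Martel and Merle \cite{MM3} then reached arbitrary parameters. Multi-solitons made of rapidly decaying excited states were constructed by Yuan in dimensions $5$ and $4$ \cite{Y2,Y3}. In dimension $3$, Kadar \cite{Ka} obtained solutions whose solitons follow logarithmically corrected paths, under a cancellation condition which corresponds to the case $\alpha=0$ of \eqref{bal}. He also conjectured an obstruction when that condition fails.

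A classification of multi-solitons by $K$ parameters was proved by Combet \cite{Co} for the supercritical generalized KdV equation, and by Chen and Jendrej \cite{CJ} for the Klein--Gordon equation. In both cases the solitons decay exponentially. For \eqref{wave}, Martel and Merle \cite{MM4} recently obtained such a classification for $N=5$ and collinear speeds, among the solutions for which \eqref{ms} holds at a rate $t^{-1/2-\delta}$.

\subsection{Comments on Theorems \ref{th:1} and \ref{th:2}}
(1) \emph{Dimensions $N\geq6$.} Existence in these dimensions was predicted in \cite{MM1}. To our knowledge it had not been proved, even for $K=2$.

\smallskip
(2) \emph{Classification.} Theorem \ref{th:2} removes the three restrictions of \cite{MM4}: on the dimension, on the speeds and on the rate. The removal of the rate is stated there as an open question.

\smallskip
(3) \emph{Dimensions $3$ and $4$.} It was conjectured in \cite{MM1} that \eqref{ms} never occurs in these dimensions. By Corollary \ref{cor}, this is true for $K\le3$, and false for $N=K=4$. For $N=3$, Theorem \ref{th:1} makes the conjecture equivalent to the statement that the algebraic system \eqref{bal} has no solution. We prove that statement only in the cases listed in Corollary \ref{cor}. It is a hyperbolic analogue of a conjecture of Bahri and Xu on point charges, see \cite{CGJL}.

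\smallskip
(4) We do not classify multi-solitons for $N=3,4$. Our nonexistence results concern \eqref{ms}, in which scales and positions converge, so they do not conflict with \cite{Ka}.

\subsection{Strategy of the proof}
We use no energy functional. The estimates take place in weighted $L^2$ spaces and Strichartz spaces in space-time, so that each soliton can be studied in its own rest frame. As for charge transfer models \cite{RSS,Ch,CJ}, the coupling between different solitons is small at large times, whatever their speeds. The splitting into one linear problem per soliton and one free problem is in the spirit of the gluing method of \cite{CDM}.

The main obstacle is the slow decay of the kernel of the linearized operator. We let the modulation parameters $a(s)$ act through the free wave that they generate, and we estimate $a''$ in $L^2$. The terms which are nonlinear in $a$ are then bounded by $\|a\|_{L^\infty}\|a''\|_{L^2}$. They can be absorbed as soon as $a$ is small, and this is why no rate is needed in \eqref{ms}. Solutions are constructed by Schauder's theorem, and differences of solutions are estimated at the regularity $\dot H^{1/2}$. Both steps tolerate the low regularity of $f$ in high dimensions.

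For $N=3,4$, the scaling parameter $a_0$ formally obeys $a_0'\sim\Theta_k(1,\ell_k)/s$ and $a_0''\log s\sim\Theta_k(1,\ell_k)/s^2$ respectively. Neither law allows $a_0$ to converge. For $N=3$, the gradient of $\Theta_k$ is in addition a force of order $s^{-2}$, which prevents the position from converging. Section \ref{s:nec} makes these observations rigorous.

\section{Preliminaries}
\subsection{Notation}
Constants may depend on $N$ and on the parameters of the solitons. Set
\[
q=\tfrac{2(N+1)}{N-2},\quad r=\tfrac{2(N+1)}{N-1},\quad \sigma=\min\Big(\tfrac34,\tfrac{N-1}{2(N-2)}\Big)>\tfrac12,\quad\gamma=\min\big(N-\tfrac52,\tfrac{N+1}2\big).
\]
Let $\jy=(1+|y|^2)^{1/2}$, $\rho_k=\langle y_k\rangle$, $\rho=\min_k\rho_k$ and $\partial=\nabla_{t,x}$. We write $(\cdot,\cdot)$ for the pairing in $y$, and $L^{2,\alpha}=\jy^{-\alpha}L^2(\R^N)$. With Lebesgue norms in space-time, we define
\begin{equation}\label{norms}
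\begin{aligned}
&\|w\|_Z=\|\rho^{-3\sigma}w\|_{L^2},&&\|w\|_S=\|\partial w\|_{L^\infty_tL^2_x}+\|w\|_{L^q}+\||D|^{\frac12}w\|_{L^r},\\
&\|F\|_Y=\|\rho^\sigma F\|_{L^2},&&\|F\|_{S^*}=\||D|^{\frac12}F\|_{L^{r'}}.
\end{aligned}
\end{equation}
Note that $\|\rho^{-4\sigma}w\|_Y=\|w\|_Z$. The advanced propagator
\[
EF(t)=\int_t^\infty\frac{\sin((t'-t)|D|)}{|D|}F(t')\,dt'
\]
satisfies $\Box EF=F$ and commutes with the boosts.

For $c>0$ small and $M_0$ large, let $\Gamma_k=\{|y_k|\leq cs_k\}$, $\Gamma_k'=\{|y_k|\le2cs_k\}$ and
\[
D_\tau=\big\{\max\big(t/M_0,\min(2t,s_1,\dots,s_K)\big)>\tau\big\}.
\]
Only large values of $\tau$ are used. On the axis $y_k=0$ we have, for $j\ne k$,
\[
s_j=\gamma_{jk}s_k+O(1),\quad|y_j|=d_{jk}s_k+O(1),\quad\gamma_{jk}=\frac{1-\ell_j\cdot\ell_k}{\sqrt{(1-|\ell_j|^2)(1-|\ell_k|^2)}}>1,\quad d_{jk}=\sqrt{\gamma_{jk}^2-1}.
\]
We can thus fix $c$ and $M_0$ so that, for large $t$, the cones $\Gamma_k'$ are disjoint and, on $\Gamma_k'$, one has $\rho=\rho_k$ and $t/M_0\le s_k\le\min(2t,s_j)$. Then
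\[
\{t>M_0\tau\}\subset D_\tau\subset\{t>\tau/2\},\qquad D_\tau\cap\Gamma_k'=\{s_k>\tau\}\cap\Gamma_k',\qquad\rho_j\approx t+|x|\ \text{ on }D_\tau\setminus\Gamma_j.
\]
The set $D_\tau$ contains the causal future of each of its points. Hence $EF$ on $D_\tau$ depends only on $F$ on $D_\tau$. A subscript $\tau$ in a norm indicates multiplication by $\one_{D_\tau}$. This multiplication is bounded on $S^*$, uniformly in $\tau$. Indeed, the time slices of $D_\tau$ are intersections of at most $K$ half-spaces, and the indicator of a half-space is a multiplier of $\dot W^{1/2,r'}$ because $\frac12<\frac1{r'}$ \cite{St}.

\subsection{The free wave equation}
\begin{lemma}\label{le:free}
\emph{(i)} For $\sigma'>\frac12$ and any $t_0$,
\[
\|\partial w\|_{L^\infty_tL^2_x}+\|\rho^{-\sigma'}\partial w\|_{L^2}+\|\rho^{-\sigma'-1}w\|_{L^2}\lesssim\|\partial w(t_0)\|_{L^2}+\|\rho^{\sigma'}\Box w\|_{L^2}.
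\]
\emph{(ii)} $\|EF\|_S+\|EF\|_Z\lesssim\|F\|_{Y+S^*}$. If $\Box w=0$, then $\|w\|_S+\|w\|_Z\lesssim\|\partial w(0)\|_{L^2}$.\\
\emph{(iii)} $\|EF\|_{L^r}+\|\partial EF\|_{L^\infty_t\dot H^{-1/2}}\lesssim\|F\|_{L^{r'}+\rho^{-\sigma-1/2}L^2}$, and $\|EF\|_Z\lesssim\|F\|_{L^{r'}}$.\\
\emph{(iv)} As $\tau\to\infty$, $\|\one_{\Gamma_k}E(\one_{\Gamma_k^c}F)\|_{Z,\tau}\leq o(1)\|F\|_{Y,\tau}$, uniformly in $F$.
\end{lemma}
\begin{proof}
(i) We use the multiplier of \cite{MS} in the coordinates $(s,y)=(s_k,y_k)$. Let $R\ge1$ and $h=|y|/(|y|+R)$. Up to the divergence of a current of size $O(|\partial w|^2+\jy^{-2}w^2)$, the product of $\Box w$ with $h\partial_{|y|}w+\frac{(N-1)h}{2|y|}w$ equals
\[
\frac{h'}2\big((\partial_sw)^2+(\partial_{|y|}w)^2\big)+\Big(\frac h{|y|}-\frac{h'}2\Big)|\nabla^{\rm ang}w|^2-\frac{N-1}4\Delta\Big(\frac h{|y|}\Big)w^2.
\]
This is nonnegative, and it controls $R^{-1}|\partial w|^2+R^{-3}w^2$ on $|y|\le R$. Integrate between two hyperplanes $t={\rm const}$, use the Hardy and energy inequalities, and sum over dyadic $R$ and over $k$. The square of the left side of (i) is then bounded by $\|\partial w(t_0)\|^2_{L^2}+\int|\Box w|(|\partial w|+\rho^{-1}|w|)$, and the Cauchy--Schwarz inequality concludes.

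(ii), (iii) By (i) and interpolation, $\|\rho^{-\sigma-\alpha}e^{\pm it|D|}h\|_{L^2}\lesssim\|h\|_{\dot H^\alpha}$ for $0\le\alpha\le1$. The bound from $Y$ to $Z$ is contained in (i), as $3\sigma>\sigma+1$. The other bounds follow from these inequalities, the Strichartz estimates, duality and the Christ--Kiselev lemma \cite{CK}, since $r'<2<r<q$.

(iv) Apply (i) with $\frac12<\sigma'<\sigma$. The parts of the source and of the solution located in $\{\rho>R\}$ contribute $O(R^{\sigma'-\sigma})$. It remains to consider $\one_{\rho_k\le R}E\one_{\rho_j\le R}$ on $L^2(t>\tau/2)$, for $j\neq k$. By the gradient bound in (i), mollifying in $x$ at a scale $h<1$ changes this operator by $O_R(h)$. The mollified kernel is $O_h((t'-t)^{-\frac{N-1}2})$. It vanishes unless $t'-t\geq|x-x'|-1$, which forces $t'-t\gtrsim t'$. For $N=3$, Huygens' principle moreover confines $t$ to an interval of bounded length for each $t'$. In all cases the Hilbert--Schmidt norm is $O_{R,h}(\tau^{-1/2})$.
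\end{proof}

We use two nonlinear estimates. The first is the fractional chain rule \cite{CW}, which gives $\|f(w)\|_{S^*}\lesssim\|w\|_S^p$. For the second, let
\[
\cR(U,w)=f(U+w)-f(U)-f'(U)w-f(w),
\]
and assume $|U|\lesssim b:=\rho^{-\sigma(N-2)}$. Separating the cases $|w|\le b$ and $|w|>b$, we find $|\cR|\lesssim b^{\frac3{N-2}}|w|^{\frac{N-1}{N-2}}+b^{\frac1{N-2}}|w|^{\frac q2}$. By H\"older's inequality,
\begin{equation}\label{NL}
\|\cR(U,w)\|_Y\lesssim\|w\|_Z^{2/3}\|w\|_{L^q}^{q/6}+\|w\|_{L^q}^{q/2}.
\end{equation}
Both terms are superlinear in $w$.

\subsection{Modulated solitons and their radiation}
In the rest of this section we fix $k$, drop it from the notation, and work in the coordinates $(s,y)$.

Let $G_0$ be smooth and radial, equal to $|y|^{2-N}$ for $|y|\geq1$. Let $G_i=\partial_{y_i}G_0$, $G=(G_0,\dots,G_N)$ and $\zeta=-\Delta G$. For small $a\in\R^{N+1}$, there is a unique translated and rescaled copy $Q_a$ of $Q$ such that
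\[
\Pi(a):=Q_a-Q-a\cdot G=O(\jy^{-N}).
\]
Moreover $|\partial_a^\alpha\partial_y^{\alpha'}\Pi|\lesssim\jy^{-N-|\alpha'|}$. We write $\Pi(a)=a\cdot\Pi^1+\Pi^2(a)$ with $\Pi^2=O(|a|^2)$, and we set
\[
\phi=G+\Pi^1=\partial_aQ_a|_{a=0},\qquad V=f'(Q)\approx\jy^{-4},\qquad\cL=-\Delta-V.
\]
The kernel of $\cL$ in $\dot H^1$ is spanned by $\phi_0,\dots,\phi_N$. The operator $\cL$ has exactly one negative eigenvalue $-\mu^2$, with a normalized Schwartz eigenfunction $\phi_-$. See \cite{Rey,DM} for these facts. Note that $\int V\phi_0=\int\zeta_0>0$.

For a bounded function $a(s)$ with values in $\R^{N+1}$, we define
\[
\Psi[a]=E(a(s)\cdot\zeta(y)),\qquad\psi[a]=\Psi[a]-a\cdot G,\qquad A(\tau)=\sup_{s\ge\tau}|a|,\qquad B(\tau)=\|a''\|_{L^2(\tau,\infty)}.
\]
Reflection about the point $(\tau,a(\tau))$ extends $a$ from $[\tau,\infty)$ to $\R$, with comparable bounds. In particular, the Gagliardo--Nirenberg inequality gives
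\begin{equation}\label{GN}
\|a'\|_{L^4(\tau,\infty)}^2\lesssim A(\tau)B(\tau).
\end{equation}

With the transform $\hat h(z)=\int e^{zs}h(s)\,ds$, the operator $E$ becomes $R_0(z)=(-\Delta+z^2)^{-1}$, for $\Re z\geq0$. The kernel of $R_0(z)$ is a multiple of $|y|^{2-N}\mathsf k(z|y|)$. Here $\mathsf k(v)$ is the multiple of the Bessel function $v^{\frac{N-2}2}K_{\frac{N-2}2}(v)$ with $\mathsf k(0)=1$. For $N=3,4,5$ it equals $e^{-v}$, $vK_1(v)$ and $(1+v)e^{-v}$ respectively. For $N=4$ and $0<|z|\le1$, the expansion of $K_1$ shows that
\begin{equation}\label{K1}
\frac{\mathsf k(z|y|)-1}{z^2|y|^2}-\frac12\log z\ \text{ is $O(1+|\log|y||)$ and has a limit as $z\to0$.}
\end{equation}

\begin{lemma}\label{le:rad}
On $D_\tau\cup\{s>\tau\}$, with $A=A(\tau)$ and $B=B(\tau)$, we have
\[
|\Psi|+|\psi|\lesssim A\jy^{-\frac{N-1}2},\qquad|\Psi|\lesssim A\jy^{2-N}+A^{1-\frac1p}B^{\frac1p}\jy^{-\frac{N-1}2}.
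\]
The last term is absent if $N=3$. If $N=4$ and $a_0=0$, then $|\Psi|\lesssim A\jy^{-3}+B\jy^{-1}$.
\end{lemma}
\begin{proof}
By causality and reflection, we may assume that $a$ is defined on $\R$. For $N=3$, use Kirchhoff's formula
\begin{equation}\label{kir}
\Psi(s,y)=\frac1{4\pi}\int\frac{\zeta(y')\cdot a(s+|y-y'|)}{|y-y'|}\,dy'.
\end{equation}
Let $N\geq4$. For fixed $y$, $\Psi$ is a convolution of $a$ in $s$. If $|y|\le2$, the kernel is $O(\langle s\rangle^{-\frac{N-1}2})$, hence integrable.

If $|y|\ge2$, the mean value property shows that the multiplier acting on $a_0$ at the frequency $\varpi$ is $\mathsf j(\varpi)|y|^{2-N}\mathsf k(i\varpi|y|)$, where $\mathsf j$ is a Schwartz function. The function $e^v\mathsf k(v)$ is $C^1$ near $0$, and it is a symbol of order $\frac{N-3}2$ at infinity. Decompose dyadically in $\varpi$. The piece $|\varpi|\lesssim1/|y|$ has a kernel of $L^1$ norm $O(|y|^{2-N})$. The piece $|\varpi|\approx2^m\ge1/|y|$ has a kernel of $L^1$ norm
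\[
O\big(|y|^{-\frac{N-1}2}2^{m\frac{N-3}2}\langle2^m\rangle^{-N}\big).
\]
For $a_i$ with $i\ge1$, these bounds gain the factors $1/|y|$ and $2^m$ respectively. By Bernstein's inequality, the part of $a$ at frequency $2^m$ is $O(\min(A,2^{-3m/2}B))$. We now sum over $m$. For $N\ge5$ we use $\frac{N-3}2>\frac3{2p}$, and for $N=4$ we split the sum at $2^m=(B/A)^{2/3}$.
\end{proof}

\begin{lemma}[Low dimensions]\label{le:low}
Let $a$ be bounded with $a''\in L^2$.\\
\emph{(i)} If $N=3$, then $|\psi-a_0'|\lesssim\int_s^{s+2\jy}|a''|$, and
\[
\|\psi(\cdot,y)\|_{L^2(\tau,\infty)}+\jy\|\partial\psi(\cdot,y)\|_{L^2(\tau,\infty)}\lesssim\|a_0'\|_{L^2(\tau,\infty)}+B(\tau).
\]
\emph{(ii)} If $N=4$, $\theta\in C_c^\infty(1,4)$ and $M\geq2$, then
\[
\int(\psi,V\phi_0)\,\theta\Big(\frac{s-\tau}M\Big)ds=\int_{\tau+M}^\infty a_0''(s)\,\big(C_0(\log M)\theta+\theta_M\big)\Big(\frac{s-\tau}M\Big)ds.
\]
Here $C_0\neq0$, and $\theta_M$ is bounded in $L^2$ and converges in $L^2$ as $M\to\infty$.
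\end{lemma}
\begin{proof}
(i) By \eqref{kir}, $\psi=\frac1{4\pi}\int\zeta(y')\cdot h(s,|y-y'|)\,dy'$, where
\begin{equation}\label{hd}
h(s,d)=\frac{a(s+d)-a(s)}d=\int_0^1a'(s+vd)\,dv.
\end{equation}
The first claim follows, since $\int\zeta_0=4\pi$ and $\int\zeta_i=0$ for $i\ge1$. In $L^2_s$, the functions $h$ and $d\,\nabla_{s,d}h$ are bounded by $\|a'\|_{L^2}$. Likewise $\partial_dh$ and $d\,\nabla_{s,d}\partial_dh$ are bounded by $\|a''\|_{L^2}$. This gives the second claim, as $\zeta_i=\partial_i\zeta_0$.

(ii) By truncation and \eqref{GN}, we may assume $a\in H^2$. By parity, $(\psi,V\phi_0)$ is obtained from $a_0''$ by the multiplier $z^{-2}((R_0(z)-R_0(0))\zeta_0,V\phi_0)$. This multiplier is bounded for $|z|\geq1$. By \eqref{K1}, it equals $-C_0\log z+C_1+o(1)$ as $z\to0$. Plancherel's theorem then gives the formula, with a function $\theta_M$ whose Fourier transform converges pointwise and is dominated by $C(1+|\log|\varpi||)|\hat\theta|$. The lower limit of integration comes from causality.
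\end{proof}

\subsection{Linearization around one soliton}
Fix functions $\eta_-,\eta_0,\dots,\eta_N\in C_c^\infty(|y|<1)$ dual to $\phi_-,\phi_0,\dots,\phi_N$. Set $\eta=(\eta_0,\dots,\eta_N)$ and
\[
h^\perp=h-(h,\eta)\cdot\phi,\qquad Ph=h-(h,\phi_-)\phi_-.
\]
We recall the limiting absorption principle \cite{Ag,JK,Je}. As an operator from $L^{2,\sigma}$ to $L^{2,-3\sigma}$, $R_0(z)$ is compact, continuous on $\Re z\ge0$, analytic on $\Re z>0$, and tends to $0$ as $z\to\infty$. Moreover $I-R_0(z)V$ is invertible on $L^{2,-3\sigma}$ for $z\neq0,\mu$. This defines $(\cL+z^2)^{-1}=(I-R_0(z)V)^{-1}R_0(z)$.

\begin{lemma}\label{le:res}
The operator $F\mapsto((\cL+z^2)^{-1}PF)^\perp$ is bounded from $L^{2,\sigma}$ to $L^{2,-3\sigma}$, uniformly for $\Re z\ge0$, $z\ne0$. It is analytic for $\Re z>0$.
\end{lemma}
\begin{proof}
The projection $P$ removes the pole at $\mu$, so only small $z$ need attention. Let $R_1=R_0(z)-R_0(0)$. Set $\fm_i=z^2$, except that $\fm_0=z$ for $N=3$ and $\fm_0=z^2\log z$ for $N=4$. We claim that, as $z\to0$,
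\begin{equation}\label{mi}
\|R_1V\phi_i\|_{L^{2,-3\sigma}}\lesssim|\fm_i|\lesssim|(R_1V\phi_i,V\phi_i)|.
\end{equation}
We have
\[
R_1V\phi_i=-z^2R_0(z)\phi_i=R_1\zeta_i-z^2R_0(z)\Pi_i^1.
\]
If $\phi_i\in L^{2,\sigma}$, the first formula shows that $R_1V\phi_i/\fm_i$ converges in $L^{2,-3\sigma}$. The remaining cases are $i=0$ with $N\le5$, and $i\ge1$ with $N=3$. There the second formula gives the same conclusion by dominated convergence. Indeed, $R_1\zeta_i/\fm_i$ is the convolution of $\zeta_0$ with a pointwise convergent kernel. For $i=0$ and $N=3,4,5$, this kernel is $O(1)$, $O(1+|\log|y||)$ and $O(|y|^{-1})$ respectively. For $i\geq1$ and $N=3$ it is $O(1)$.

If $\phi_i\in L^2$, taking $z$ real shows that the pairing of the limit with $V\phi_i$ is $-\|\phi_i\|_{L^2}^2$. In the two other cases the limit is a nonzero constant, and $\int V\phi_0\neq0$. This proves \eqref{mi}.

Now let $h=(\cL+z^2)^{-1}F=b\cdot\phi+h^\perp$. Then
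\[
(I-R_0(0)V)h^\perp=b\cdot R_1V\phi+R_1Vh^\perp+R_0(z)F.
\]
The Fredholm operator on the left has kernel ${\rm Span}(\phi_i)$. Hence $\|h^\perp\|\lesssim\|F\|+\sum_i|b_i\fm_i|$. The pairing of the left side with $V\phi_i$ vanishes, and $(R_1V\phi_j,V\phi_i)=0$ for $j\neq i$ by parity. Hence $|b_i\fm_i|\lesssim\|F\|+o(1)\|h^\perp\|$, and the lemma follows.
\end{proof}

Fix $\vartheta\in C_c^\infty(0,1)$ with $\int\vartheta=1$ and $\int s\vartheta=0$, and let $\cA b(s)=\int\vartheta(s')b(s+s')\,ds'$. On any half-line $(\tau,\infty)$,
\[
\|\cA b\|_{H^2}\lesssim\|b\|_{L^2},\qquad\|b-\cA b\|_{H^2}\lesssim\|b''\|_{L^2}.
\]
For $a\in H^2$, and $g\in Y$ supported in $\Gamma$, we write $\psi=\psi[a]$ and define
\begin{align*}
\|(a,g)\|_\tau&=\|a''\|_{L^2(\tau,\infty)}+\|\jy^{-3\sigma}\psi\|_{L^2(s>\tau)}+\|\jy^\sigma g\|_{L^2(s>\tau)},\\
F(a,g)&=g+a''\cdot\Pi^1-V(\psi+Eg),\\
m(a,g)&=a-\cA a-\cA(\psi+Eg,\eta),\qquad\xi_\tau(a,g)=\int_\tau^{\tau+1}(\psi+Eg,\eta_-)\,ds.
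\end{align*}
For $L\geq1$ and $\tau\geq T$, let $\omega(\tau)=L+\tau-T$. If $a\to0$ and $B\le\omega^{-\beta}$ with $\beta>2$, a dyadic summation gives
\begin{equation}\label{hardy}
|a'|\lesssim\omega^{\frac12-\beta},\qquad|a|\lesssim\omega^{\frac32-\beta},\qquad\|a\|_{H^2(\tau,\infty)}\lesssim\omega(\tau)^{2-\beta}.
\end{equation}

\begin{proposition}\label{pr:lin}
The following holds for $\tau$ and $T$ large.\\
\emph{(i)} If $a\in H^2(\tau,\infty)$, and $g\in Y$ is supported in $\Gamma$, then
\[
\|(a,g)\|_\tau\lesssim\|\one_\Gamma F(a,g)\|_{Y,\tau}+\|m(a,g)\|_{H^2(\tau,\infty)}+|\xi_\tau(a,g)|.
\]
\emph{(ii)} Let $\beta>2$ and let $F$ be supported in $\Gamma$. Assume that $\|F\|_{Y,\tau}+\|m\|_{H^2(\tau,\infty)}\le\omega(\tau)^{-\beta}$ for $\tau\geq T$, and that $|\xi|\le L^{-\beta}$. Then there is a unique such pair $(a,g)$ on $s>T$ with
\[
\one_\Gamma F(a,g)=F,\qquad m(a,g)=m,\qquad\xi_T(a,g)=\xi.
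\]
It satisfies $\|(a,g)\|_\tau\lesssim\omega(\tau)^{-\beta}$, uniformly in $L$ and $T$.
\end{proposition}
\begin{proof}
{\bf Step 1.} Removal of the cone. On $\{s>\tau\}\setminus\Gamma$ we have $\jy\gtrsim\tau$. Since $4\sigma<4$, and by Lemma \ref{le:free}(i) with $K=1$ and $\sigma'<\sigma$, we get, for $\tau\to\infty$,
\begin{equation}\label{cone}
\begin{aligned}
\|\jy^\sigma\one_{\Gamma^c}(F(a,g)-g)\|_{L^2(s>\tau)}&\le o(1)\|(a,g)\|_\tau,\\
\|\jy^{-3\sigma}E(\one_{\Gamma^c}g)\|_{L^2(s>\tau)}&\le o(1)\|\jy^\sigma g\|_{L^2(s>\tau)}.
\end{aligned}
\end{equation}
It is therefore enough to prove (i) and (ii) with $\Gamma$ replaced by the whole space and $\rho$ by $\jy$. For (i), the first error is absorbed. For (ii), truncating $g$ to $\Gamma$ gives an approximate right inverse, which a Neumann series corrects. Uniqueness follows from (i). In the rest of the proof, $\|F\|_\tau=\|\jy^\sigma F\|_{L^2(s>\tau)}$.

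\medskip
{\bf Step 2.} Proof of (i). Extend $a$ to $H^2(\R)$ and extend $g$ by zero. Let $F=F(a,g)$ and
\[
h=\Psi[a]+a\cdot\Pi^1+Eg=a\cdot\phi+\psi+Eg.
\]
Then $h\in L^2_sL^{2,-3\sigma}$ and $h=E(Vh+F)$. Thus $\hat h=(\cL+z^2)^{-1}\hat F$ on $i\R$, that is,
\begin{equation}\label{split}
h=h_c+h_-\phi_-,\qquad\hat h_c=(\cL+z^2)^{-1}P\hat F,\qquad h_-''-\mu^2h_-=(F,\phi_-),\qquad h_-\in L^2.
\end{equation}
By Lemma \ref{le:res} and the Paley--Wiener theorem, $h_c^\perp$ on $s>\tau$ depends only on $F$ on $s>\tau$, and $\|\jy^{-3\sigma}h_c^\perp\|_{L^2(s>\tau)}\lesssim\|F\|_\tau$.

On $(\tau,\infty)$, $h_-$ equals $Ce^{-\mu(s-\tau)}$ up to an error $O(\|F\|_\tau)$ in $L^2$. Since $\xi_\tau=\int_\tau^{\tau+1}(h^\perp,\eta_-)\,ds$, we have $|C|\lesssim|\xi_\tau|+\|F\|_\tau$. This bounds $h^\perp=h_c^\perp+h_-\phi_-$. Next, $b=(h,\eta)$ satisfies
\begin{equation}\label{ag}
b''=(F,\eta)-(h^\perp,\cL\eta),\qquad a=\cA b+m,\qquad g=F-a''\cdot\Pi^1+V(h-a\cdot\phi).
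\end{equation}
These formulas bound successively $b''$, then $a''$ and $a-b$, then $h-a\cdot\phi$, then $g$. Finally they bound $\psi=h-a\cdot\phi-Eg$.

\medskip
{\bf Step 3.} Proof of (ii). Suppose first that $F$ vanishes for large $s$, and extend it by zero for $s<T$. Define $h$ by \eqref{split}, using the transform on $\Re z>0$. Then $h_c$, and hence $b$, vanish for large $s$. On $s>T$, add to $h_-$ the multiple of $e^{-\mu(s-T)}$ which gives $\xi_T$ the required value, and define $a$ and $g$ by \eqref{ag}. On $s>T$,
\[
h=E(Vh+F)=E(a\cdot V\phi+a''\cdot\Pi^1+g)=\Psi[a]+a\cdot\Pi^1+Eg,
\]
so $(a,g)$ solves the problem. The Green function of the equation for $h_-$ decays exponentially, so $\|h_-\|_{L^2(\tau,\infty)}\lesssim\omega(\tau)^{-\beta}$. The other bounds follow as in Step 2. By \eqref{hardy}, $a$ is bounded in $H^2$ independently of the support of $F$. A general $F$ is therefore handled by truncation and a weak limit.
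\end{proof}

\section{Decomposition around the sum of $K$ solitons}
Let $\chi_k=\chi(y_k/(cs_k))$, where $\chi$ is a smooth cutoff equal to $1$ on $|y|\le1$ and to $0$ on $|y|\ge2$. The unknowns are small functions $a_k(s_k)$ on $[T,\infty)$ and two sources $g\in Y$, $\ff\in S^*$ on $D_T$. We write $\Psi_k=\Psi[a_k]$, $\psi_k=\psi[a_k]$, and we set, on $D_T$,
\begin{equation}\label{dec}
u=\cW+\sum_k\Phi_k+w,\qquad\Phi_k=\Psi_k+\chi_k\Pi_k(a_k),\qquad w=E(g+\ff).
\end{equation}
We also set
\[
g_k=\one_{\Gamma_k}g,\qquad g_0=g-\sum_kg_k,\qquad w_k=E(g-g_k+f(w)),\qquad e_k=\sum_{j\neq k}(W_j+\Psi_j).
\]
From now on $A$ and $B$ are summed over $k$. The relevant sizes are
\[
X(\tau)=\sum_k\|(a_k,g_k)\|_\tau+\|g_0\|_{Y,\tau}+\|\ff\|_{S^*,\tau},\qquad I(\tau)=\sum_k\|\one_{\Gamma_k}V_ke_k\|_{Y,\tau}.
\]

On $\Gamma_k$ we have $u=Q_{a_k}+\psi_k+w+e_k$. Moreover, dropping the index,
\begin{equation}\label{boxphi}
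\Box\Phi=\chi\big(f(Q_a)-f(Q)\big)+\chi\,\partial_s^2\Pi(a)+[\Box,\chi]\Pi(a).
\end{equation}
If $a\in H^2$, then $\Box\Phi\in Y$, and $\Phi=E\Box\Phi$ by density. Define $\cN_0$ outside $\bigcup_k\Gamma_k$, and $\cN_k$ on $\Gamma_k$, by
\begin{align*}
\cN_0&=f(u)-f(w)-\sum_j\big(f(W_j)+\Box\Phi_j\big),\\
\cN_k&=f(u)-f(w)-f(Q_{a_k})-V_k(\psi_k+w+e_k)-\sum_{j\ne k}f(W_j)-\partial_s^2\Pi_k^2(a_k),
\end{align*}
and extend them by zero. Given $\ff=f(w)$, the function $u$ solves \eqref{wave} on $D_T$ if and only if the other two equations of the following system hold:
\begin{equation}\label{sys}
\ff=f(w),\qquad g_0=\cN_0,\qquad\one_{\Gamma_k}F(a_k,g_k)=\one_{\Gamma_k}V_k(w_k+e_k)+\cN_k.
\end{equation}

The parameters are selected by the modulation condition
\begin{equation}\label{mod}
(Q_{a_k},\eta)=\cA(u,\eta)\quad\text{in the frame $(s_k,y_k)$.}
\end{equation}
Write $(Q_a-Q,\eta)=a+\fb(a)$, so that $\fb(a)=O(|a|^2)$. When $\ff=f(w)$, condition \eqref{mod} is equivalent to
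\begin{equation}\label{mod2}
m(a_k,g_k)=\cA(w_k+e_k,\eta)-(1-\cA)\fb(a_k).
\end{equation}

\begin{lemma}\label{le:nl}
Let $\e>0$. If $\tau$ is large enough and $A(\tau)+X(\tau)$ is small enough, then
\begin{multline*}
\|f(w)\|_{S^*,\tau}+\|\cN_0\|_{Y,\tau}+\sum_k\Big(\|\cN_k\|_{Y,\tau}+\|\one_{\Gamma_k}w_k\|_{Z,\tau}+\|(1-\cA)\fb(a_k)\|_{H^2(\tau,\infty)}\Big)\\
\le\e(X+I)+C_\e\tau^{\sigma-\frac{N+3}2}.
\end{multline*}
Moreover, for $j\neq k$,
\begin{equation}\label{int}
\|\one_{\Gamma_k}V_kW_j\|_{Y,\tau}\lesssim\tau^{-\gamma},\qquad\|\one_{\Gamma_k}V_k\Psi_j\|_{Y,\tau}\lesssim A\tau^{-\gamma}+(A\tau^{-\gamma})^{1-\frac1p}B^{\frac1p},
\end{equation}
and the last term is absent if $N=3$.
\end{lemma}
Note that $\frac{N+3}2-\sigma>\gamma$.
\begin{proof}
On $D_\tau$, $w$ agrees with $E(\one_{D_\tau}(g+\ff))$, whose $S$ and $Z$ norms are $O(X)$. Hence $\|f(w)\|_{S^*,\tau}\lesssim X^p$. The bound on $w_k$ then follows from Lemma \ref{le:free}(ii) and (iv). The term in $\fb$ is $O(AB)$ by \eqref{GN}.

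Let $U=u-w$. By Lemma \ref{le:rad}, $|U|\lesssim\rho^{-\sigma(N-2)}$. Thus, by \eqref{NL}, we may replace $f(u)-f(w)$ by $f(U)+f'(U)w$. Since $\sigma<1$, the following quantities are small multiples of $\rho^{-\sigma(N-2)}$: $|U|$ outside the cones, and $|Q_{a_k}-Q_k|+|\psi_k|+|e_k|$ on $\Gamma_k$. By the homogeneity and continuity of $f'$, we obtain on $\Gamma_k$
\[
|f(U)+f'(U)w-f(Q_{a_k})-V_k(\psi_k+w+e_k)|\le\e\rho^{-4\sigma}(|\psi_k|+|w|)+\e V_k|e_k|+C_\e|e_k|^p.
\]
Outside the cones, we obtain $|f(U)+f'(U)w|\le\e\rho^{-4\sigma}|w|+|U|^p$.

On $D_\tau\setminus\Gamma_j$, where $\rho_j\approx t+|x|$, Lemma \ref{le:rad} gives
\begin{equation}\label{far}
|W_j|^p+|\Psi_j|^p+|\chi_j\Pi_j(a_j)|^p\lesssim\rho_j^{-N-2}+A^{p-1}B\rho_j^{-p\frac{N-1}2}.
\end{equation}
The $Y$ norm of the right side on this set is $O(\tau^{\sigma-\frac{N+3}2}+A^{p-1}B)$, because $(p-1)\frac{N-1}2\ge4\sigma$. Finally,
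\[
|\partial_s^2\Pi^2(a)|\lesssim\rho^{-N}(A|a''|+|a'|^2)\ \text{ on }\Gamma_k,\qquad|\Box\Phi_k|\lesssim\rho^{-N}(|a''|+|a'|^2)+\rho^{-N-2}\ \text{ on }\Gamma_k'\setminus\Gamma_k.
\]
These terms are handled by \eqref{GN}, since $\jy^{-N}\in L^{2,\sigma}$ and $\rho\gtrsim\tau$ in the second region.

For \eqref{int}, use Lemma \ref{le:rad} and $\|\jy^\sigma V\|_{L^2(|y|\le cs)}\lesssim s^{(\frac N2-3)_+}$. For $N\ge4$, the second term comes with the factor $\tau^{-\min(\frac{N-2}2,2)}$, and $\min(\frac{N-2}2,2)\ge\gamma(1-\frac1p)$.
\end{proof}

\begin{lemma}\label{le:en}
Assume that $a_k\to0$ and $B(\tau)+\|g\|_{Y,\tau}+\|\ff\|_{S^*,\tau}\lesssim\tau^{-\beta}$, with $\beta>2$. Then $\|\partial(u-\cW)(t)\|_{L^2}\lesssim t^{\frac32-\beta}$.
\end{lemma}
\begin{proof}
We have $\|\partial w(t)\|_{L^2}\lesssim t^{-\beta}$. Write $\Phi=\chi(Q_a-Q)+(\Psi-\chi a\cdot G)$. By \eqref{hardy}, the first term has energy norm $O(t^{\frac32-\beta})$. The second term equals $-E(\chi a''\cdot G+[\Box,\chi](a\cdot G))$. This source is supported in $\Gamma'$ and is $O(|a''|\jy^{2-N}+|a'|s^{1-N}+|a|s^{-N})$. Its norm in $L^1_tL^2_x(t>\tau)$ is $O(\tau^{1-\beta})$, by the Cauchy--Schwarz inequality on dyadic time intervals.
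\end{proof}

\section{A priori estimates on multi-solitons}
\begin{proposition}\label{pr:ap}
Let $N\geq3$ and let $u$ be a multi-soliton. For $T$ large, $u$ has a decomposition \eqref{dec} on $D_T$ which satisfies \eqref{sys} and \eqref{mod}. Moreover $A(\tau)\to0$ and $X(\tau)\lesssim\tau^{-\gamma}$. If $N=3$ and $\Theta_k(1,\ell_k)=0$ for all $k$, then $X(\tau)=o(\tau^{-1/2})$.
\end{proposition}
\begin{proof}
{\bf Step 1.} Approximation with finite norms. Let $S_n\to\infty$. Set $v_n=u-\cW$ for $t\le S_n$, and continue $v_n$ for $t\geq S_n$ as the solution of $\Box v_n=f(v_n)$. We use the small data theory \cite{KM,BCLPZ} and Lemma \ref{le:free}. On $t\ge S_n$, the $S$ and $Z$ norms of $v_n$ are $o_n(1)$. Also $v_n=E\Box v_n+v_n^{\rm lin}$, where $v^{\rm lin}_n$ is a free wave of energy $o_n(1)$. The function $u_n=\cW+v_n$ satisfies $\Box u_n=f(u_n)+H_n$, where
\[
H_n=-\one_{t>S_n}\Big(\cR(\cW,v_n)+f'(\cW)v_n+f(\cW)-\sum_kf(W_k)\Big),\qquad\|H_n\|_Y=o_n(1).
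\]

Fix $T$ large, independent of $n$. By \eqref{ms} and the inverse function theorem, condition \eqref{mod} for $u_n$ defines smooth functions $a_k$ on $[T,\infty)$. They satisfy $A(\tau)\le\alpha(\tau)+o_n(1)$, where $\alpha$ is independent of $n$ and tends to $0$. They belong to $H^2$, because $v_n\in Z$ and $s^{2-N}\in L^2(T,\infty)$.

Set $w=v_n-\sum_k\Phi_k$, $\ff=f(w)$ and $g=\Box w-\ff$. By \eqref{boxphi} and Lemma \ref{le:free}, $w\in S\cap Z$. Hence $\ff\in S^*$, and $g\in Y$ by \eqref{NL} and the pointwise bounds in the proof of Lemma \ref{le:nl}. So $X(\tau)$ is finite. It is continuous and tends to $0$ as $\tau\to\infty$. We have $w=E(g+\ff)+v_n^{\rm lin}$ on $D_T$. Consequently \eqref{sys}, \eqref{mod2} and Lemma \ref{le:nl} hold up to errors $o_n(1)$.

\medskip
{\bf Step 2.} Smallness. Let
\[
J(\tau)^2=\sum_k\int_{s_k>\tau,\ |y_k|<1}|u_n-Q_{a_k}|^2,\qquad J_1(\tau)^2=J(\tau)^2-J(\tau+1)^2.
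\]
On $|y_k|<1$ we have $\psi_k+Eg_k=u_n-Q_{a_k}-w_k-e_k-v_n^{\rm lin}$. So $|\xi_\tau(a_k,g_k)|$ is bounded by $J_1$ and by terms estimated in Lemma \ref{le:nl}. By \eqref{int} and Young's inequality, $I\le\e X+C_\e\tau^{-\gamma}$. Proposition \ref{pr:lin}(i) and Lemma \ref{le:nl} now provide $\delta_0>0$ such that
\begin{equation}\label{boot}
X(\tau)\le\delta_0\quad\Longrightarrow\quad X(\tau)\lesssim J_1(\tau)+\tau^{-\gamma}+o_n(1).
\end{equation}
By \eqref{ms}, the right side is as small as we wish for $T$ and $n$ large. By continuity, starting from $\tau=+\infty$, we get $X\le\delta_0$ on $[T,\infty)$.

\medskip
{\bf Step 3.} Decay. Since $J\lesssim X+I+o_n(1)$, estimate \eqref{boot} gives, for some $C>1$,
\[
J(\tau+1)^2\le(1-C^{-1})J(\tau)^2+\tau^{-2\gamma}+o_n(1).
\]
Iterating and using \eqref{boot} again, we find $X(\tau)\lesssim\tau^{-\gamma}+o_n(1)$, with a constant independent of $n$.

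Suppose $N=3$ and $\Theta_k(1,\ell_k)=0$ for all $k$. Then $\sum_{j\neq k}W_j=O(\jy s^{-2})$ on $\Gamma_k$, so $I\lesssim\tau^{-3/2}+A\tau^{-1/2}$. In this case $\tau^{-\gamma}$ can be replaced by $o(\tau^{-1/2})$ throughout.

\medskip
{\bf Step 4.} Passage to the limit. On bounded intervals, $a_k$ is independent of $n$ for $n$ large. The kernels in Lemma \ref{le:rad} are integrable, so $\Psi_k$ and $w$ converge pointwise as $n\to\infty$. Along a subsequence, $g$ and $\ff$ converge weakly. The limits satisfy \eqref{dec}, $\ff=f(w)$ and \eqref{mod}, hence also \eqref{sys}. The bounds on $X$ persist by lower semicontinuity.
\end{proof}

\section{Proof of Theorem \ref{th:1}: existence}
\subsection{Dimensions $N\ge5$}
Let $\beta=\gamma-\frac14>2$ and $\omega(\tau)=1+\tau-T$. For $\delta>0$, let $\cC_T$ be the set of solutions $(a,g,\ff)$ of \eqref{sys} and \eqref{mod} on $D_T$ such that $a_k\in H^2$ and
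\begin{equation}\label{ball}
X(\tau)\le\delta\,\omega(\tau)^{-\beta}\quad\text{for all }\tau\geq T.
\end{equation}
For an element of $\cC_T$, the function $u-\cW$ is the image under $E$ of a source in $Y+S^*$. So $u$ is a solution of \eqref{wave} for $t>M_0T$, and it is a multi-soliton by Lemma \ref{le:en}. Define $\bz_T(u)\in\R^K$ by
\[
\bz_T(u)_k=\int_T^{T+1}(u-Q_k,\eta_-)\,ds_k.
\]
The following proposition contains Theorem \ref{th:1} for $N\geq5$.

\begin{proposition}\label{pr:ex}
For every small $\delta>0$ there are $\delta'>0$ and $T_0$ such that, for $T\ge T_0$ and $|\bz|<\delta'$, the set $\cC_T$ has an element with $\bz_T(u)=\bz$.
\end{proposition}
\begin{proof}
{\bf Step 1.} The map. Let $\mathcal B$ be the set of triples $(a,g,\ff)$ satisfying \eqref{ball}, in the separable reflexive space $H^2\times Y\times S^*$. It is convex and closed, and it is bounded by \eqref{hardy}. Hence it is compact and metrizable for the weak topology.

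To $(a,g,\ff)\in\mathcal B$ we associate the following triple. Its components $\ff$ and $g_0$ are $f(w)$ and $\cN_0$. Its components $(a_k,g_k)$ are given by Proposition \ref{pr:lin}(ii) with $L=1$. There we take for $F$ and $m$ the right sides of \eqref{sys} and \eqref{mod2}, and
\[
\xi=\bz_k-\int_T^{T+1}(Q_{a_k}-Q_k+w_k+e_k,\eta_-)\,ds_k.
\]
A fixed point of this map is the required element of $\cC_T$.

\medskip
{\bf Step 2.} Invariance of $\mathcal B$. We have $(Q_a-Q,\eta_-)=O(|a|^2)$, and $A\lesssim\delta$ by \eqref{hardy}. We also have $\tau^{-\gamma}\le T^{-1/4}\omega^{-\beta}$. By Lemma \ref{le:nl}, the image triple therefore satisfies
\[
X\le C\big(\e\delta+\delta^2+|\bz|+C_\e T^{-1/4}\big)\omega^{-\beta}.
\]
Choosing successively $\e$, $\delta$, $\delta'$ and $T_0$, we see that $\mathcal B$ is invariant.

\medskip
{\bf Step 3.} Continuity. Along a weakly convergent sequence in $\mathcal B$, the $a_k$ converge in $C^1_{\rm loc}$ and the $\Psi_k$ converge pointwise and boundedly. By Rellich's theorem and $p<q$, the functions $w$ converge in $L^p_{\rm loc}$. The derivatives $a_k''$ enter all expressions linearly. So $f(w)$, $\cN_0$ and the data $F,m,\xi$ converge in the sense of distributions. Being bounded, they converge weakly. The equations for the new $(a_k,g_k)$ are linear and have a unique solution, so the map is weakly continuous. The Schauder--Tychonoff theorem gives a fixed point.
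\end{proof}

For $N=3,4$ we assume \eqref{bal} and run the same argument with $L=T$, $m=0$ and $\xi=0$, on the set where $X(\tau)\le\tau^{-\beta}$. Condition \eqref{mod} is not needed for existence. By Lemma \ref{le:nl}, it suffices to choose $\beta\in(2,\frac{N+3}2-\sigma)$ and to show that $I(\tau)=o(\tau^{-\beta})$ on this set, uniformly in $T$.

\subsection{Dimension $4$}
Take $\beta=\frac94$. By \eqref{bal}, $\sum_{j\ne k}W_j=O(\jy s^{-3})$ on $\Gamma_k$. This term contributes $O(\tau^{-5/2})$ to $I$. By Lemma \ref{le:rad}, the components $a_{j,i}$ with $i\ge1$ contribute $O(A\tau^{-5/2}+B\tau^{-1/2})=O(\tau^{-\beta-1/2})$.

It remains to consider a scaling component $a_0$. By Lemma \ref{le:low}(ii), for fixed $\theta\in C_c^\infty(1,4)$,
\[
\Big|\int a_0''(s)\,\theta\Big(\frac{s-\tau}M\Big)ds\Big|\lesssim\frac{M^{1/2}X(\tau+M)}{\log M}.
\]
Insert a smooth dyadic partition of unity in $s-\tau$ into $a_0(\tau)=\int_\tau^\infty(s-\tau)a_0''\,ds$. We use the above bound at the scales $M\geq\tau^{1/2}$, and the Cauchy--Schwarz inequality at smaller scales. This gives $|a_0(\tau)|\lesssim\tau^{\frac32-\beta}/\log\tau$. By \eqref{int}, the contribution of $a_0$ to $I$ is $O(\tau^{-\beta}(\log\tau)^{-2/3})$, as required.

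\subsection{Dimension $3$}
Take $\beta=\frac{17}8$. The scaling parameters are now coupled at leading order, and we add an explicit correction to them.

\medskip
{\bf Step 1.} The correction. By Lemma \ref{le:low}(i), $\|a_{j,0}'\|_{L^2(\tau,\infty)}\lesssim X(\tau)$. Hence $|a_{j,0}|+|a_j'|\lesssim s^{\frac12-\beta}$ and $|a_j|\lesssim s^{\frac32-\beta}$. For $j\neq k$, formula \eqref{kir} and $\zeta_i=\partial_i\zeta_0$ then give, on $\Gamma_k$,
\begin{equation}\label{3a}
|\Psi_j|\lesssim s^{-\frac12-\beta},\qquad\|\one_{\Gamma_k}\partial\Psi_j(\cdot,y)\|_{L^2(\tau,\infty)}\lesssim\tau^{-1-\beta}.
\end{equation}
Here $(s,y)=(s_k,y_k)$, and we used that $s_j+|y_j-y'|$ increases at a rate bounded below along the lines $y={\rm const}$. By \eqref{bal}, on the axis $y=0$, the sum $\sum_{j\ne k}W_j$ is $O(s^{-2})$ and its first derivatives are $O(s^{-3})$. Its second derivatives are $O(s^{-3})$ on $\Gamma_k$. Thus
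\[
h_k(s):=\sum_{j\neq k}(W_j+\Psi_j)\big|_{y=0}=O(s^{-2}),\qquad\|h_k'\|_{L^2(\tau,\infty)}\lesssim\tau^{-5/2}.
\]
Let $\kappa_{jk}=\gamma_{jk}+d_{jk}>1$. We solve the system
\begin{equation}\label{delay}
(a_k^*)'(s)+\sum_{j\neq k}\frac{a_j^*(\kappa_{jk}s)}{d_{jk}s}=-h_k(s),\qquad s\geq T.
\end{equation}
In the variable $\log s$ this is a convolution equation. Its symbol on $s^{-\nu}$ is the matrix $-\nu\,{\rm Id}+(\one_{j\neq k}\kappa_{jk}^{-\nu}/d_{jk})$. The determinant has finitely many zeros in the strip $\frac34\le\Re\nu\le1$. Fix $\nu\in(\frac34,1)$ whose vertical line contains none of them. On that line the inverse symbol belongs to $H^1$, so it is the Fourier transform of an integrable kernel. Extending $h_k$ by zero for $s<T$, we obtain a solution which is linear in $h$. Uniformly in $T$, it satisfies
\[
|a_k^*|\lesssim s^{-\nu},\qquad|(a_k^*)'|\lesssim s^{-1-\nu},\qquad\|(a_k^*)''\|_{L^2(\tau,\infty)}\lesssim\tau^{-\frac32-\nu}.
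\]
The last two bounds are read from \eqref{delay}. By dominated convergence, $a^*$ depends weakly continuously on $a$.

\medskip
{\bf Step 2.} The modified system. We regard $a_k^*$ as a scaling component. In the definitions of $\Phi_k$, $Q_{a_k}$ and $\Pi^2_k(a_k)$, we replace $a_k$ by $a_k^*+a_k$. We keep $\psi_k=\psi[a_k]$ and the definition of $X$. Then \eqref{sys} is unchanged, provided that we add $-(a_k^*)''\Pi^1_0$ to $\cN_k$ and set
\[
e_k=\psi[a_k^*]+\sum_{j\ne k}\big(W_j+\Psi[a_j^*+a_j]\big).
\]
By \eqref{hd}, $|\psi[a_k^*]|\lesssim s^{-1-\nu}$. So the proof of the first estimate of Lemma \ref{le:nl} applies, with an additional error $O(\tau^{-\frac32-\nu})$.

By \eqref{kir}, on the axis of $\Gamma_k$ we have $\Psi[a_j^*]=a_j^*(\kappa_{jk}s)/(d_{jk}s)+O(s^{-2-\nu})$. Moreover $\partial\Psi[a_j^*]=O(s^{-2-\nu})$ on $\Gamma_k$. By \eqref{delay} and Lemma \ref{le:low}(i), the leading terms of $e_k$ cancel on the axis. Together with \eqref{3a} and the bounds on $\sum_{j\ne k}W_j$, this yields
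\[
\|\one_{\Gamma_k}e_k(\cdot,y)\|_{L^2(\tau,\infty)}\lesssim\jy\,\tau^{-\frac32-\nu}+\jy^2\max(\tau,|y|)^{-\frac52}.
\]
Since $\jy^\sigma V\lesssim\jy^{-13/4}$, we get $I(\tau)\lesssim\tau^{-9/4}=o(\tau^{-\beta})$. A fixed point therefore exists. Lemma \ref{le:en}, applied to $a^*+a$, shows that it is a multi-soliton.

\section{Proof of Theorem \ref{th:1}: necessity}\label{s:nec}
Let $N\in\{3,4\}$, so that $\gamma=N-\frac52$. Let $u$ be a multi-soliton, decomposed as in Proposition \ref{pr:ap}. We fix $k$ and drop it from the notation, except in $g_k$, $c_k$, $\Theta_k$ and $\ell_k$.

\medskip
{\bf Step 1.} The scaling law. Let $F=F(a,g_k)$. We use \eqref{sys}, Lemma \ref{le:nl}, \eqref{cone} and $A\to0$. They show that $F=\one_\Gamma V\sum_{j\neq k}W_j$ up to an error $o(\tau^{-\gamma})$ in $\jy^{-\sigma}L^2(s>\tau)$. Pairing the definition of $F$ with $\phi_0\in L^{2,-\sigma}$, we find
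\[
(\psi,V\phi_0)=-(F,\phi_0)+a''\cdot(\Pi^1,\phi_0)+\big[(g_k,\phi_0)-(Eg_k,V\phi_0)\big].
\]
We test this identity against $\theta(s/M)$, where $\theta\in C_c^\infty(1,4)$, and let $M\to\infty$.

The term in $a''$ contributes $O(A/M)$. The bracket is obtained from $g_k$ by pairing with the multiplier $(R_0(0)-R_0(z))V\phi_0$. This multiplier is bounded in $L^{2,-\sigma}$ and tends to $0$ as $z\to0$. By Plancherel's theorem and causality, the bracket contributes $o(M^{1/2})\|g_k\|_{Y,M}=o(M^{3-N})$. By dominated convergence in the main term, we obtain, with a constant $C>0$,
\begin{equation}\label{law}
\int(\psi,V\phi_0)\,\theta(s/M)\,ds=-M^{3-N}\Big(C\,\Theta_k(1,\ell_k)\int\theta(s)s^{2-N}ds+o(1)\Big).
\end{equation}

\medskip
{\bf Step 2.} Vanishing of $\Theta_k(1,\ell_k)$. Let $N=3$. By \eqref{hd} and an integration by parts, the left side of \eqref{law} is $O(A(M))=o(1)$. Hence $\Theta_k(1,\ell_k)=0$.

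Let $N=4$, and apply Lemma \ref{le:low}(ii) with $\tau=0$. The functions $M^2a_0''(M\cdot)$ are bounded in $L^2(1,\infty)$. They converge weakly to $0$, because $a_0\to0$. So the term in $\theta_M$ is $o(1/M)$. Choose $\theta(s)=s\theta_0(s)$, where $\theta_0\ge0$ and $\sum_{m\in\mathbb Z}\theta_0(2^{-m}s)=1$. Then \eqref{law} becomes
\[
\int s\,a_0''(s)\,\theta_0(2^{-m}s)\,ds=\frac{C'\Theta_k(1,\ell_k)+o(1)}m,\qquad C'\neq0.
\]
Two integrations by parts show that the partial sums in $m$ of the left side are $O(\sup|a_0|)$. Since $\sum1/m$ diverges, $\Theta_k(1,\ell_k)=0$.

\medskip
{\bf Step 3.} Vanishing of $\partial\Theta_k(1,\ell_k)$ for $N=3$. By Step 2 and Proposition \ref{pr:ap}, we now have $X(\tau)=o(\tau^{-1/2})$. Let $\Theta=\Theta_k(t,x-x_k)$. It is homogeneous of degree $-1$ in $(s,y)$, and $\Box\Theta=0$ on $\Gamma$. We claim that, on the box $\Omega=\{M<s<2M,\ |y|<cM\}$,
\begin{equation}\label{3b}
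\nabla_{s,y}u=(0,\nabla_yQ_a)+\nabla_{s,y}\Theta+o(1)\quad\text{in }L^2(\Omega).
\end{equation}
Indeed, the energy bound for $w$ and Lemma \ref{le:low}(i) show that $\partial w$ and all the $\partial\psi_j$ are $O(M^{1/2}X(M))$ in $L^2(\Omega)$. The terms $\partial_sQ_a$ and $\partial(a_j\cdot G)$, $j\ne k$, are
\[
O\Big(A+\sum_j\big(M^{1/2}\|a_{j,0}'\|_{L^2(M,\infty)}+\|a_j'\|_{L^2(M,CM)}\big)\Big)
\]
in $L^2(\Omega)$. This is $o(1)$ by Lemma \ref{le:low}(i) and \eqref{GN}. Finally $\partial(\sum_{j\neq k}W_j-\Theta)=O(M^{-3})$ on $\Omega$.

The stress-energy tensor $\mathsf T[u]$ is divergence free, since $f(u)\in L^1_tL^2_x$ locally in time. Take $0\le\theta\in C_c^\infty(1,2)$, and a radial cutoff $\chi_0\in C_c^\infty(|y|<c)$ equal to $1$ near $0$. Consider the vector field
\[
\Xi=\chi_0(y)\big(\theta(s)\partial_{y_i}+\theta'(s)y_i\partial_s\big).
\]
Where $\chi_0=1$, the only nonzero component of its deformation tensor $\pi$ is a multiple of $\theta''y_i$. Hence $\pi^M=M^{-1}\pi(\cdot/M)$ satisfies $|\pi^M|\lesssim|y|M^{-2}$ and $|\nabla\pi^M|\lesssim M^{-2}$. We insert \eqref{3b} into the identity $\int\mathsf T[u]\cdot\pi^M=0$, and examine the terms at the order $1/M$.

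\begin{itemize}
\item The remainder in \eqref{3b} contributes $o(1/M)$, because $\pi^M\nabla Q_a$ and $\pi^M\partial\Theta$ are $O(1/M)$ in $L^2(\Omega)$.
\item Replacing $u^6$ by $Q_a^6$ costs at most $C\int_\Omega(M^{-2}\jy^{-4}|u-Q_a|+M^{-1}|u-Q_a|^6)=o(1/M)$. Here we use $u-Q_a=\psi+w+e$, the $Z$ bounds on $\psi$ and $w$, and $|e|\lesssim1/M$. For the sixth power we use $\int_\Omega w^6\lesssim MX^6$, and $\psi^6\lesssim\jy^{-4}\psi^2$ with Lemma \ref{le:low}(i).
\item The terms involving only $Q_a$ would vanish by the reflection $y_i\mapsto-y_i$ if $Q_a$ were centered at $0$. Its center is $o(1)$, so they are $o(1/M)$.
\item The terms which are quadratic in $\Theta$ integrate to $0$, because $\Box\Theta=0$.
\end{itemize}
After multiplication by $M$, the remaining cross term converges by dominated convergence. Its limit is the integral against $\pi$ of the bilinear stress tensor of $c_k/|y|$ and $\Theta$. The divergence of that tensor is $-4\pi c_k\delta_{y=0}\partial\Theta$. Hence $\int\theta(s)\partial_{y_i}\Theta(s,0)\,ds=0$, and $\nabla_y\Theta(1,0)=0$ by homogeneity. Also $\partial_s\Theta(1,0)=-\Theta(1,0)=0$. This completes the proof of Theorem \ref{th:1}.

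\section{Proof of Theorem \ref{th:2}}
Let $N\geq5$, and let $\beta$, $\omega$ and $\cC_T$ be as in Proposition \ref{pr:ex}. Part (i) follows from Proposition \ref{pr:ap} and Lemma \ref{le:en}. Since $\gamma>\beta$, Proposition \ref{pr:ap} also shows that every multi-soliton belongs to $\cC_T$ for $T$ large, and that $\bz_T(u)\to0$. The other two parts rest on the following estimate.

\begin{proposition}\label{pr:un}
There is $\nu>0$ such that, for $\delta$ small and $T$ large, any two elements of $\cC_T$ satisfy, for $\tau\geq T$,
\[
\|\tilde u-u\|_{L^r(D_\tau)}+\sup_{t>M_0\tau}\|\partial(\tilde u-u)(t)\|_{\dot H^{-1/2}}\lesssim e^{-\nu(\tau-T)}|\bz_T(\tilde u)-\bz_T(u)|.
\]
\end{proposition}

\subsection{Proof of Theorem \ref{th:2}, assuming Proposition \ref{pr:un}}
Part (ii) is immediate. By Propositions \ref{pr:ex} and \ref{pr:un}, for $T\ge T_0$ and $|\bz|<\delta'$ there is a unique $u_{T,\bz}\in\cC_T$ with $\bz_T(u_{T,\bz})=\bz$.

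Distinct values of $\bz$ give distinct elements of $\mathcal M$. Indeed, the difference $d$ of two such solutions belongs to $L^r(D_T)$, and $d=E(\mathcal Pd)$ with $|\mathcal P|\lesssim(|u|+|\tilde u|)^{p-1}$. The potential $\mathcal P$ lies in $L^{\frac{N+1}2}$ on bounded time intervals, and $\frac1{r'}-\frac1r=\frac2{N+1}$. If $d$ vanishes for large $t$, Lemma \ref{le:free}(iii), applied on short time intervals, gives $d=0$ on $D_T$.

Thus $\mathcal U_T=\{u_{T,\bz}:|\bz|<\delta'\}\subset\mathcal M$ is a copy of an open ball of $\R^K$. For $T'>T$, the restriction of $u_{T,\bz}$ to $D_{T'}$ belongs to $\cC_{T'}$. By \eqref{ball} and \eqref{hardy}, $|\bz_{T'}(u_{T,\bz})|<\delta'$ once $T'-T$ is large enough. We may therefore choose $T_n\to\infty$ such that the sets $\mathcal U_{T_n}$ increase, and their union is $\mathcal M$. The inclusions are continuous by Proposition \ref{pr:un}. By invariance of domain, they are open embeddings.

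So $\mathcal M$ is a topological manifold which is an increasing union of open $K$-cells. By Brown's theorem \cite{Br}, such a space is homeomorphic to $\R^K$. A compact subset of $\mathcal M$ lies in one $\mathcal U_{T_n}$, where Proposition \ref{pr:un} gives the continuity stated in (iii).

\subsection{Proof of Proposition \ref{pr:un}}
We underline differences: $\ul a=\tilde a-a$, $\ul w=\tilde w-w$, $\ul Q_k=Q_{\tilde a_k}-Q_{a_k}$, and so on. Let $d=\tilde u-u$ and $\bw=|w|+|\tilde w|$. Set
\[
g_k^\sharp=\one_{\Gamma_k}\big(V_k(\ul\psi_k+\ul w)-\ul a_k''\cdot\Pi^1\big),\qquad H=\Box\ul w-\sum_kg_k^\sharp,
\]
\[
x(\tau)=\sum_k\|(\ul a_k,g_k^\sharp)\|_\tau+\|\ul w\|_{Z,\tau},\qquad\bar x(\tau)=\omega(\tau)^{-\beta}\sup_{\tau'\ge\tau}\omega(\tau')^\beta x(\tau').
\]
Both functions are nonincreasing, and they are finite by \eqref{ball}. By \eqref{hardy}, on $(\tau,\infty)$,
\begin{equation}\label{dh}
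|\ul a'|\lesssim\omega(\tau)^{\frac12}\bar x(\tau),\qquad|\ul a|\lesssim\omega(\tau)^{\frac32}\bar x(\tau),\qquad\|\ul a\|_{H^2}\lesssim\omega(\tau)^2\bar x(\tau).
\end{equation}
Below, $o(1)$ denotes a quantity which is arbitrarily small, uniformly for $\tau\ge T$, when $\delta$ is small and $T\ge T_0(\delta)$.

\medskip
{\bf Step 1.} A rough bound. We claim that
\begin{equation}\label{rough}
\|d\|_{L^r(D_\tau)}+\sup_{t>M_0\tau}\|\partial d(t)\|_{\dot H^{-1/2}}\lesssim\omega^2\bar x.
\end{equation}
We first check that $d\in L^r(D_T)$. By \eqref{boxphi}, $\rho^{\sigma+\frac12}\Box\Phi_k\in L^2$, so $\Phi_k\in L^r$. Since $\|\partial w(t)\|_{L^2}\lesssim_Tt^{-\beta}$, integration in time gives $\|w(t)\|_{H^1}\lesssim_Tt^{1-\beta}$. So $w\in L^r$, and the same holds for $\tilde\Phi_k$ and $\tilde w$.

Next, $d=E(\mathcal Pd)$, where $|\mathcal P|\lesssim\rho^{-4}+|u-\cW|^{p-1}+|\tilde u-\cW|^{p-1}$. By \eqref{boxphi} and Lemma \ref{le:free}(ii), $u-\cW$ and $\tilde u-\cW$ are $O(\delta)$ in $L^q(D_T)$. The last two terms are thus small in $L^{\frac{N+1}2}$, and they are absorbed in Lemma \ref{le:free}(iii). The left side of \eqref{rough} is therefore bounded by a multiple of
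\[
\|\rho^{\sigma-\frac72}d\|_{L^2(D_\tau)}\le\|d\|_{Z,\tau}\lesssim x+\sum_k\|\Box\ul\Phi_k\|_{Y,\tau}\lesssim\omega^2\bar x.
\]

\medskip
{\bf Step 2.} Estimate of the source. We claim that
\begin{equation}\label{Hest}
\|EH\|_{Z,\tau}+\sum_k\Big(\|\one_{\Gamma_k^c}\ul\Psi_k\|_{Z,\tau}+\|\ul\fb''\|_{L^2(\tau,\infty)}\Big)\le o(1)\bar x,
\end{equation}
where $\ul\fb=\fb(\tilde a_k)-\fb(a_k)$.

We have $6\sigma<N$. By Lemma \ref{le:rad}, \eqref{dh} and $\omega\le\tau$,
\[
\|\one_{\Gamma_k^c}\ul\Psi_k\|_{Z,\tau}\lesssim\big(\tau^{4-\frac N2-3\sigma}+\tau^{1-3\sigma+\frac6{N+2}}\big)\bar x.
\]
Both exponents are negative. For the second one this amounts to $(N+1)(N+2)>12(N-2)$.

Next, $|\ul\fb''|$ and $\rho^N|\partial_s^2\ul\Pi^2|$ are bounded by a multiple of $|a||\ul a''|+|a'||\ul a'|+(|a''|+|a'|^2)|\ul a|$, where $a$ stands for either solution. By \eqref{ball}, \eqref{hardy} and \eqref{dh}, this is $O(\delta\bar x)$ in $L^2(\tau,\infty)$. On $\Gamma_k'\setminus\Gamma_k$, the other terms of $\Box\ul\Phi_k$ are $O(\rho^{-N}(|\ul a''|+|\ul a'|/s+|\ul a|/s^2+|a'||\ul a|/s))$. Their $Y$ norm is $O(\tau^{\sigma-\frac N2}\bar x)$.

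What remains of $H$ is $f(\tilde u)-f(u)$ outside the cones. On $\Gamma_k$ it is
\[
\int_0^1\Big[\big(f'(u_\theta)-V_k\big)(\ul\psi_k+\ul w)+f'(u_\theta)\ul e_k+\big(f'(u_\theta)-f'(Q_\theta)\big)\ul Q_k\Big]d\theta,
\]
where $u_\theta=u+\theta d$ and $Q_\theta=Q_{a_k}+\theta\ul Q_k$. Fix $\e>0$. As in Lemma \ref{le:nl}, both $|f'(u_\theta)|$ outside the cones and $|f'(u_\theta)-V_k|$ on $\Gamma_k$ are at most $\e\rho^{-4\sigma}+C_\e\bw^{p-1}$. Write $u_\theta-Q_\theta=v+w_\theta$, where $v$ is the convex combination of $\psi_k+e_k$ and $\tilde\psi_k+\tilde e_k$, and $|w_\theta|\le\bw$. Since $|\ul Q_k|\lesssim|\ul a_k||Q_\theta|$,
\[
|f'(u_\theta)-f'(Q_\theta)||\ul Q_k|\lesssim|\ul a_k|\big(\rho^{-4}(|v|+\bw)+|v|^p+\rho^{2-N}\bw^{p-1}\big).
\]
By \eqref{int}, \eqref{far}, \eqref{ball} and Lemma \ref{le:rad}, the function $\rho^{-4}(|v|+\bw)+|v|^p$ has $Y$ norm $O(\delta\omega^{-\beta})$ on $\Gamma_k\cap D_\tau$. With \eqref{dh}, it follows that $H=H_1+H_2$, where
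\[
\|H_1\|_{Y,\tau}\le(C\e+o(1))\bar x,\qquad|H_2|\le C_\e\bw^{p-1}\Big(|d|+\sum_k\one_{\Gamma_k}|\ul a_k|\rho^{2-N}\Big).
\]
By H\"older's inequality, \eqref{rough} and \eqref{dh}, $\|H_2\|_{L^{r'}(D_\tau)}\lesssim C_\e(\delta\omega^{-\beta})^{p-1}\omega^2\bar x$. This is $o(1)\bar x$, because $\beta(p-1)\geq2$. Lemma \ref{le:free} now gives \eqref{Hest}.

\medskip
{\bf Step 3.} Exponential decay. Let $w_k^\sharp=\ul w-Eg_k^\sharp=E(H+\sum_{j\neq k}g_j^\sharp)$. By \eqref{Hest} and Lemma \ref{le:free}(iv), $\|\one_{\Gamma_k}w_k^\sharp\|_{Z,\tau}\le o(1)\bar x$. By the definition of $g_k^\sharp$ and by \eqref{mod},
\[
\one_{\Gamma_k}F(\ul a_k,g_k^\sharp)=\one_{\Gamma_k}V_kw_k^\sharp,\qquad m(\ul a_k,g_k^\sharp)=\cA(w_k^\sharp+\ul e_k,\eta)-(1-\cA)\ul\fb.
\]
Proposition \ref{pr:lin}(i) and \eqref{Hest} yield
\begin{equation}\label{key}
x(\tau)\lesssim\sum_k\Big|\int_\tau^{\tau+1}(d-\ul Q_k,\eta_-)\,ds_k\Big|+o(1)\bar x(\tau).
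\end{equation}
Let $J(\tau)^2=\sum_k\int_{s_k>\tau,\,|y_k|<1}|d-\ul Q_k|^2$. Then $J\lesssim x+o(1)\bar x$. So \eqref{key} implies
\[
J(\tau+1)\le\theta_1J(\tau)+o(1)\bar x(\tau)
\]
for a constant $\theta_1<1$. Iterating, and using \eqref{key} again, we get $x(\tau+n)\lesssim(\theta_1^n+o(1))\bar x(\tau)$ for all $n\geq1$.

Let $\mathcal X=\omega^\beta\bar x$. We obtain $\mathcal X(\tau+n)\le C(1+n)^\beta(\theta_1^n+o(1))\mathcal X(\tau)$. Fix $n$ large, then $\delta$ small and $T$ large. Then $\mathcal X(\tau+n)\le\frac12\mathcal X(\tau)$, so $\mathcal X$ decays exponentially. It also follows that $\bar x(T)=\mathcal X(T)\le2(1+n)^\beta x(T)$.

Finally, $|(\ul Q_k,\eta_-)|\lesssim\delta|\ul a_k|\lesssim\delta\bar x(T)$. So \eqref{key} at $\tau=T$ gives $\mathcal X(T)\lesssim|\bz_T(\tilde u)-\bz_T(u)|$. Together with \eqref{rough}, this proves Proposition \ref{pr:un}.

\section{Proof of Corollary \ref{cor}}
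The conditions $\Theta_k(1,\ell_k)=0$ read $\sum_{j\neq k}d_{jk}^{2-N}c_j=0$. They cannot hold if all the $c_j$ have the same sign. For $K=2,3$, a symmetric matrix with zero diagonal and positive off-diagonal entries is invertible, so they cannot hold either.

For $N=4$, take the four speeds $(\pm\sqrt{\mathsf a},\pm\sqrt{\mathsf b},0,0)$ and equal scales. Let $\iota_k$ be the sign of the first coordinate of $\ell_k$. Then \eqref{bal} reduces to
\[
\frac1{\mathsf b(1-\mathsf a)}=\frac1{\mathsf a(1-\mathsf b)}+\frac1{\mathsf a+\mathsf b}.
\]
This holds for $\mathsf a=\frac12$ and $\mathsf b=\frac{\sqrt{13}-1}6$, and these values satisfy $\mathsf a+\mathsf b<1$.

Finally, let $N=3$ and $\ell_k=(\tanh\alpha_k,0,0)$, and assume \eqref{bal}. Restrict $\Theta_k$ to the hyperbola $(t,x_1)=(\cosh\alpha,\sinh\alpha)$, and set $v=e^{2\alpha}$, $v_k=e^{2\alpha_k}$, $b_k=c_k\sqrt{v_k}$. Then \eqref{bal} implies that each function
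\[
P_k(v)=\sum_{j\neq k}\frac{b_j}{|v-v_j|}
\]
has a double zero at $v_k$. This is the one-dimensional case of the Bahri--Xu problem, which is settled in \cite{CGJL}. We give a short argument.

The $b_j$ do not all have the same sign, so $\sum_jb_j/|v-v_j|$ vanishes at some point $v_0$. Replace $v$ by $1/(v-v_0)$, and $b_j$ by $b_j/|v_j-v_0|$. This preserves the double zeros, and now $\sum_jb_j=0$. Then
\[
0=\sum_kb_k\big(2v_k^3P_k'(v_k)+3v_k^2P_k(v_k)\big)=\sum_{j<k}b_jb_k|v_j-v_k|=-\int_\R\Big(\sum_{v_j<v}b_j\Big)^2dv<0,
\]
which is a contradiction.

\begin{thebibliography}{99}
\bibitem{Ag} S. Agmon, Spectral properties of Schr\"odinger operators and scattering theory, Ann. Scuola Norm. Sup. Pisa 2 (1975).
\bibitem{Br} M. Brown, The monotone union of open $n$-cells is an open $n$-cell, Proc. Amer. Math. Soc. 12 (1961).
\bibitem{BCLPZ} A. Bulut, M. Czubak, D. Li, N. Pavlovi\'c and X. Zhang, Stability and unconditional uniqueness of solutions for energy critical wave equations in high dimensions, Comm. Partial Differential Equations 38 (2013).
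\bibitem{Ch} G. Chen, Strichartz estimates for wave equations with charge transfer Hamiltonian, arXiv:1610.05226.
\bibitem{CJ} G. Chen and J. Jendrej, Asymptotic stability and classification of multi-solitons for Klein--Gordon equations, arXiv:2301.10279.
\bibitem{CGJL} H. Chen, J. Ge, K. Jia and Z. Lu, On a conjecture of Bahri--Xu, arXiv:2101.10023.
\bibitem{CK} M. Christ and A. Kiselev, Maximal functions associated to filtrations, J. Funct. Anal. 179 (2001).
\bibitem{CW} M. Christ and M. Weinstein, Dispersion of small amplitude solutions of the generalized Korteweg--de Vries equation, J. Funct. Anal. 100 (1991).
\bibitem{Co} V. Combet, Multi-soliton solutions for the supercritical gKdV equations, Comm. Partial Differential Equations 36 (2011).
\bibitem{CDM} C. Cort\'azar, M. del Pino and M. Musso, Green's function and infinite-time bubbling in the critical nonlinear heat equation, J. Eur. Math. Soc. 22 (2020).
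\bibitem{CMM} R. C\^ote, Y. Martel and F. Merle, Construction of multi-soliton solutions for the $L^2$-supercritical gKdV and NLS equations, Rev. Mat. Iberoam. 27 (2011).
\bibitem{DM} T. Duyckaerts and F. Merle, Dynamics of threshold solutions for energy-critical wave equation, Int. Math. Res. Pap. (2008).
\bibitem{Je} A. Jensen, Spectral properties of Schr\"odinger operators and time-decay of the wave functions. Results in $L^2(\R^m)$, $m\geq5$, Duke Math. J. 47 (1980); Results in $L^2(\R^4)$, J. Math. Anal. Appl. 101 (1984).
\bibitem{JK} A. Jensen and T. Kato, Spectral properties of Schr\"odinger operators and time-decay of the wave functions, Duke Math. J. 46 (1979).
\bibitem{Ka} I. Kadar, Construction of multi-soliton solutions for the energy critical wave equation in dimension 3, arXiv:2409.05267.
\bibitem{KM} C. Kenig and F. Merle, Global well-posedness, scattering and blow-up for the energy-critical focusing non-linear wave equation, Acta Math. 201 (2008).
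\bibitem{Ma} Y. Martel, Asymptotic $N$-soliton-like solutions of the subcritical and critical generalized Korteweg--de Vries equations, Amer. J. Math. 127 (2005).
\bibitem{MM1} Y. Martel and F. Merle, Construction of multi-solitons for the energy-critical wave equation in dimension 5, Arch. Ration. Mech. Anal. 222 (2016); arXiv:1504.01595.
\bibitem{MM2} Y. Martel and F. Merle, Inelasticity of soliton collisions for the 5D energy critical wave equation, Invent. Math. 214 (2018).
\bibitem{MM3} Y. Martel and F. Merle, Existence of multi-solitons with any parameters for the 5D energy critical wave equation, arXiv:2510.19609.
\bibitem{MM4} Y. Martel and F. Merle, Classification of multi-solitons in one sense of time for the 5D energy-critical wave equation, arXiv:2609.09967.
\bibitem{MS} J. Metcalfe and C. Sogge, Long-time existence of quasilinear wave equations exterior to star-shaped obstacles via energy methods, SIAM J. Math. Anal. 38 (2006).
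\bibitem{Rey} O. Rey, The role of the Green's function in a non-linear elliptic equation involving the critical Sobolev exponent, J. Funct. Anal. 89 (1990).
\bibitem{RSS} I. Rodnianski, W. Schlag and A. Soffer, Dispersive analysis of charge transfer models, Comm. Pure Appl. Math. 58 (2005).
\bibitem{St} R. Strichartz, Multipliers on fractional Sobolev spaces, J. Math. Mech. 16 (1967).
\bibitem{Y1} X. Yuan, On multi-solitons for the energy-critical wave equation in dimension 5, arXiv:1809.05414.
\bibitem{Y2} X. Yuan, Construction of excited multi-solitons for the 5D energy-critical wave equation, arXiv:2005.11496.
\bibitem{Y3} X. Yuan, Construction of excited multi-solitons for the focusing 4D cubic wave equation, arXiv:2103.04168.
\end{thebibliography}
\end{document}
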